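# Exact Planar Shortest Paths, Planar Flows and Edit Distance in a Constant Number of MPC Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute exact single-source shortest paths in a directed planar graph with a straight-line drawing in O(1) rounds of massively parallel computation (MPC). Negative lengths are allowed. The algorithm is deterministic and uses n^δ memory per machine and n^{1+γ} memory in total, for any constants δ, γ > 0. It yields constant-round algorithms for exact planar maximum flow, planar bipartite perfect matching, edit distance and longest common subsequence. Earlier constant-round results for distances and flows in this memory regime were approximate, and those for planar graphs were undirected.

## 1. Introduction

In the MPC model, each machine stores, sends and receives O(n^δ) words of O(log n) bits per round. An algorithm is *fully scalable* if it works for every constant δ > 0. Under the one-versus-two-cycles conjecture, even planar connectivity needs Ω(log n) rounds. A drawing of the graph removes this obstacle.

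A *plane digraph* has vertices with O(log n)-bit integer coordinates, and its underlying simple graph is drawn with non-crossing straight segments. An edge may carry arcs in both directions.

### Previous results

- Holm and Tětek [HT] obtained O(1)-approximate distances in undirected plane graphs in O(1) rounds, with n^{2/3+Ω(1)} memory per machine.
- Chang and Zheng [CZ] gave fully scalable O(1)-round algorithms, with linear total memory, for (1+ε)-approximate shortest paths and maximum flow in undirected plane graphs. Chang and Quek [CQ] still quote this shortest-path bound in October 2026.
- Hajiaghayi, Seddighin and Sun [HSS] computed (1+ε)-approximate edit distance and longest common subsequence (LCS) in O(1) rounds. The edit distance result was extended to symmetric weights in [CZ], with Õ(n^{2−δ}) total memory.
- Exact distances take O(log n) rounds by repeated min-plus squaring with polynomial total memory. For planar digraphs with nonnegative lengths, Klein and Subramanian [KS] achieve polylogarithmic time with linearly many processors.
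- Koo [Koo] computes exact LCS in O(log n) rounds with Õ(n²) total memory.

I know of no earlier fully scalable o(log n)-round algorithm for exact distances, directed reachability or exact maximum flow in plane graphs, or for exact edit distance, even with arbitrary polynomial total memory.

### New results

Fix constants δ, γ > 0. All input numbers are integers of absolute value n^{O(1)}. All algorithms below are deterministic and use **O(1) rounds**, O(n^δ) memory per machine and polynomial local computation.

**Theorem 1.** Given an n-vertex plane digraph with possibly negative arc lengths, we can decide whether it has a negative cycle using O(n^{1+γ}) total memory. If it has none, we can compute exact distances and a shortest-path tree from a given source within the same bounds.

**Corollary 2.** With O(n^{1+γ}) total memory, we can compute in a plane digraph:

- an exact maximum flow and minimum cut between two given vertices;
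- a feasible flow for given supplies and demands, if one exists;
- a perfect matching of the underlying graph, if it is bipartite and has one.

**Corollary 3.** With O(n^{2+γ}) total memory, we can compute exactly the edit distance (with arbitrary, possibly asymmetric costs), the LCS length and the dynamic time warping distance of two length-n sequences. The same holds for all-pairs distances in a plane digraph without negative cycles.

The total memory is larger than in the approximation algorithms of [CZ], and larger by a factor n^γ than for LCS in [Koo]. The constant number of rounds is not optimized.

### Approach

The starting point is the *pseudo-separator* method of Gan, Wirth and Zhang [GWZ] for grid graph connectivity. They find a separator that is suboptimal but good enough from a small summary of the input, making polynomially many cuts at once. They then solve the parts and compress the problem onto the separator. Related schemes appear in [HT, CZ].

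For directed distances, compression is the difficulty: the distance table of a separator can be as large as the graph. We therefore measure a separator by the number of directed trees or paths that cover it. The proof has three parts.

1. Pseudo-separators of an Euler tour, alternated with reweighting, reduce this number by a polynomial factor per step. We end with a separator made of few directed paths of nonpositive arcs (Sections 3 and 6).
2. A second pseudo-separator, found from a sample, solves reachability in possibly nonplanar graphs covered by few paths. This gives approximate distances on the separator (Section 4).
3. A constant number of approximate computations give exact distances, even with negative lengths (Section 5).

Reducing the number of sources goes back to Kao and Klein [KK]. Directed path separators are used in [KS] and by Thorup [Tho]. Other borrowed ideas are credited where they appear.

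## 2. Conventions

Let n be the number of vertices of the input. Fix a small constant τ > 0 and put

t = ⌈n^τ⌉, β = ⌈n^{τ²}⌉, λ = ⌈n^{τ⁴}⌉, Λ = λ⁴.

We assume n is sufficiently large. In particular, Λ ≤ t. Hidden constants may depend on τ and on the exponent bounding the numbers involved. However, **exponents in t^{O(1)} are absolute constants**.

A computation on N ≤ n^{O(1)} words is *cheap* if it takes O(1) rounds, t^{O(1)} memory per machine and N·t^{O(1)} total memory. Sorting and prefix sums are cheap and deterministic [Goo, GSZ]. Hence so are table lookups, copying, and taking minima within groups. Independent instances can be processed together as a *batch*.

We use the following case of the Lipton–Tarjan theorem [LT].

**Separator fact.** In a planar graph with at most 2t³ vertices, one can find in polynomial time O(t²) vertices whose removal leaves components of at most t² vertices.

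A *branching* is a forest of out-trees. For lengths w and a potential p, write

w⁺ = max(w, 0) and w_p(uv) = w(uv) + p(u) − p(v).

The *mass* of a walk P is ‖P‖ = Σ_{e∈P} |w(e)|.

An *instance* (H, w, b) consists of a subgraph H of the input drawing, integer lengths w with no negative cycle, and offsets b(v) ∈ ℤ ∪ {∞}. A path P starting at u has value val(P) = b(u) + w(P). A single vertex counts as a path. The *solution* d(v) is the least value of a path ending at v.

Given D ≥ max |b|, an *E-solution* is an integer function g ≥ d such that

g(v) ≤ val(P) + E for every path P to v with ‖P‖ ≤ D.

We solve two problems by mutual recursion.

- **EXACT:** compute d.
- **APPROX:** given D, compute a (D/λ³)-solution.

## 3. Tours and pseudo-separators

A *dart* is a pair (v, e), where e is an undirected edge at v. Let next_v(e) be the next edge clockwise around v. For an edge set T, define a permutation of the darts by

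- σ_T(v, e) = (v, next_v(e)) if e ∉ T;
- σ_T(v, e) = (u, next_u(e)) if e = uv ∈ T.

The cycles of σ_T follow the boundary of a thin neighbourhood of (V, T). They are therefore realized by disjoint simple closed curves. After a shear, we may assume that all vertices have distinct x-coordinates.

The next two lemmas are undirected preliminaries in the spirit of [CZ].

**Lemma 4.** Labelling the cycles of σ_T and numbering the darts along each cycle is cheap.

*Proof.* Consider items with keys and weights, linked into disjoint directed paths and cycles. To *trace* them is to find, for each item, the least key in its component and, on a path, the last item and the total weight up to it. Two tracings suffice: the first selects a dart on each cycle, and the second ranks the cycle after cutting it there.

We use ordinary list contraction. Suppose the items outside a set Y have been traced with Y deleted. Splice them out, absorbing their weights and keys into the adjacent items of Y. A tracing of the resulting instance on Y extends to all items by lookups.

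First suppose that the N items are partitioned into at most t³ sequences, called *spines*. Suppose also that the links, together with the edges between consecutive spine items, form a planar multigraph. If N ≤ t⁴, use one machine.

Otherwise cut the spines into at most 2t³ blocks of at most ⌈N/t³⌉ items. Contracting the blocks gives a planar graph. Apply the separator fact on one machine, and let Y be the items in the removed blocks.

Trace each remaining component recursively, and then trace the spliced instance on Y recursively. Each of these instances has O(N/t) items and O(t²) spines, namely its blocks. Each is a minor of the original planar multigraph. The recursion has constant depth, so this case is cheap.

For the general case, build a balanced t-ary tree over the vertices in x-order. At each node, bottom-up, trace σ_T restricted to the darts at that node's vertices. At a leaf, the components are runs in the clockwise order, so sorting and prefix sums suffice.

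At an inner node, draw vertical lines between its children. Insert a dummy item, of weight 0 and key ∞, wherever a link crosses a line. This adds at most t items per dart. Deleting the dummies leaves the children's instances, which are already traced. The spliced instance on the dummies is planar with the vertical lines as spines, so the first case applies. ∎

**Lemma 5.** It is cheap to label the connected components of a plane graph and to extend a given forest F to a spanning tree of each component.

*Proof.* Taking T to be all edges in Lemma 4 gives the facial walks of each component. A face is the outer face of its component exactly when one of its corners at its leftmost vertex contains the leftward direction.

For each bounded face, take its lowest corner at its leftmost vertex v and delete the lower edge of that corner. The face across this edge is outer, or extends to the left of v, or has a lower corner at v. Thus following deleted edges from face to face always leads to the outer face. The deleted edges form a spanning tree of the dual, so the remaining edges form a spanning tree T₀ of the component.

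Applying Lemma 4 to T₀ and to F labels their components. Root T₀ at the start of its tour. In each tree of F not containing the root, take the vertex visited first and add its T₀-parent edge. That edge leads to a tree of F visited earlier, so the result is a spanning tree. ∎

Now let H be connected, with N vertices, m ≤ 3N edges and a spanning tree T. Number the darts 1, …, 2m along the single cycle of σ_T. Let v_i be the vertex of dart i. The following facts are standard.

- **(T1)** The v_i form a closed walk in T. It moves along the edge at a tree dart and stays put at a non-tree dart.
- **(T2)** For a tree edge e = uv, the darts at vertices on v's side of T − e form a cyclic interval. The dart (u, e) immediately precedes it.
- **(T3)** Place the darts on a circle and join the two darts of each edge by a chord. No two tree chords cross, by (T2). No two non-tree chords cross, because the non-tree edges run disjointly outside the tour curve.

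Depths, ancestor tests, subtree sums and the vertices of a specified tree path follow from the tour by sorting and prefix sums.

**Lemma 6.** Let H be a connected plane digraph with N > t³ vertices. Let F be a spanning branching with k trees. The following can be found cheaply.

**(a)** A vertex set Z such that F[Z] has O(k/t + t²) trees and every component of H − Z has O(N/t) vertices.

**(b)** If k ≤ t³: a family of O(t³) directed paths of F, with total vertex set Z, and a partition of V − Z into *pieces* of O(N/t) vertices. No edge joins two pieces. Each piece has at most four designated paths that contain all its neighbours in Z.

*Proof.* Extend F to a spanning tree T. Call the k − 1 added edges *connectors*.

(a) Cut the tour into at most 2t³ blocks. Each block has at most ⌈2m/t³⌉ darts, of which at most ⌈2k/t³⌉ belong to connectors. Join two blocks if they are cyclically consecutive or contain the two darts of an edge. This graph is planar by (T3): draw tree chords inside the circle, draw the others outside, and contract the blocks.

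Apply the separator fact. Let Z contain v_i and v_{i+1} for every dart i in a removed block. Each removed block gives a walk in T, which its connectors split into O(k/t³ + 1) walks in F. Hence F[Z] has O(k/t + t²) trees.

Let v ∉ Z and let i be a dart at v. The next dart clockwise at v is i + 1 or i′ + 1, where i′ is the other dart of the same edge. In the second case v_{i′+1} = v, so i′ is not in a removed block either. Thus all darts at v lie in one remaining component of the block graph. Adjacent vertices outside Z lie in the same component. Each component contains O(N/t) darts, which proves (a).

(b) We use a decomposition similar to Jacobson's for balanced parentheses [Jac]. Cut the tour into O(t³) blocks of O(N/t) darts, so that a connector dart can only be last in its block.

Call a non-tree edge *long* if its darts lie in different blocks. The long edges between two given blocks form a *bundle*. By (T3):

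- the bundles form an outerplanar graph on the blocks, so there are O(t³) of them;
- within a block, the darts of a bundle are consecutive among the long darts;
- no long dart lies between the darts of a non-tree edge contained in one block.

Cut each block just before the first dart of each of its bundles. This gives O(t³) intervals, called *cells*. Non-tree edges join each cell to at most one other cell, its *partner*.

For a cell I = [i, j], let V(I) = {v_i, …, v_j} and let P_I be the tree path from v_i to v_j. It lies in V(I) and uses no connector. It is therefore the union of at most two directed paths of F. These paths form our family.

Suppose v ∈ V(I) is not on P_I. Then v_i and v_j lie in one component of T − v. Let u be the neighbour of v in that component. The interval given by (T2) for uv meets I but contains neither i nor j. So this interval, and the dart preceding it, lie in I.

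Consequently all darts at v lie in I, and all tree neighbours of v lie in V(I). Its other neighbours lie in V(I) or V(I′), where I′ is the partner. Also, v lies in no other V(J), so v ∉ Z.

Take as pieces the sets (V(I) ∪ V(I′)) − Z, omitting I′ if there is no partner. Every neighbour of such a piece lies in the piece, on P_I, or on P_{I′}. ∎

## 4. Digraphs covered by few paths

This section does not use planarity. A related primitive, iterated composition of functions, underlies [HSS].

**Lemma 7.** Let the vertices of a digraph be partitioned into directed paths C₁, …, C_k, called *chains*, with k ≤ t^{O(1)}. Suppose every other arc, called a *cross arc*, goes from some C_i to some C_j with i < j. Then it is cheap to find, for every vertex a and every j, the first vertex of C_j reachable from a.

*Proof.* Let N be the number of vertices and pos(x) the position of x on its chain. Position |C_j| + 1 means that no vertex of C_j is reachable.

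**Normalization.** For each x and j, consider the cross arcs into C_j that leave x or a later vertex of its chain. Give x one arc to the earliest of their heads, and discard the old cross arcs. This is a suffix-minimum computation and preserves reachability. If N ≤ kt, finish on one machine.

Call a path of cross arcs from a *leading* if each of its vertices is the first one reachable from a on its chain. Every such first vertex y is the end of a leading path. Indeed, if y ≠ a, then y is entered from a reachable vertex of an earlier chain. By normalization, the first reachable vertex of that chain also has an arc to y. Now use induction.

**Sample.** Sample every t-th vertex of each chain, and both ends. Let x⁻ be the last sample at or before x, and x⁺ the first sample at or after x. The sample graph has the induced chain orders and an arc x⁻ → y⁺ for each cross arc x → y. Reachability in it implies reachability in the original graph.

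The sample graph has at most 3N/t vertices. Solve it recursively. For a sample r, let φ_j(r) be the original position of the first vertex of C_j that r reaches in the sample graph. Along every chain, φ_j is nondecreasing.

**Pseudo-separator.** Put M = kt². Call the gap between consecutive samples r, r′ *heavy* if φ_j(r′) − φ_j(r) > M for some j. For each chain and each j, at most |C_j|/M gaps have this property. So there are at most kN/M heavy gaps.

Let Y be the set of vertices strictly inside heavy gaps. Then |Y| ≤ N/t, and

φ_j(x⁺) ≤ φ_j(x⁻) + M for all x ∉ Y and all j. (1)

**Local searches.** Define the window

W(x) = ⋃_j { y ∈ C_j : φ_j(x⁺) − kM ≤ pos(y) ≤ φ_j(x⁺) }.

Let L(a) consist of a and, for each cross arc a → x, the vertices reachable from x inside W(x). Windows have t^{O(1)} vertices, so each L(a) can be computed on one machine.

*Claim.* If x_p, …, x_q is a subpath of a leading path and has no interior vertex in Y, then x_q ∈ L(x_p).

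Assume p < q and put x = x_{p+1}. Take p < l ≤ q, with x_l ∈ C_j. Since the path is leading, pos(x_l) ≤ φ_j(x⁺). For p < i < l, inequality (1) and the sample arc x_i⁻ → x_{i+1}⁺ give

φ_j(x_i⁺) ≤ φ_j(x_{i+1}⁺) + M.

There are fewer than k such steps. Hence

φ_j(x⁺) ≤ pos(x_l⁺) + (k − 1)M ≤ pos(x_l) + kM.

So every such x_l lies in W(x), which proves the claim.

**Compression.** Form a graph on Y with the induced chain orders and arcs a → y for all y ∈ (L(a) ∩ Y) − {a}. Solve it recursively.

Let ψ_j(y) be the first position of L(y) on C_j. For each a and j, return the least ψ_j(y), where y is a or is reachable in the compressed graph from L(a) ∩ Y. Reachable sets are unions of chain suffixes, so suffix minima compute this value.

Every returned vertex is reachable from a. Conversely, cut a leading path at its vertices in Y and apply the claim to each part. This shows that the first reachable vertex is found.

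There are two recursive calls, each on at most 3N/t vertices and at most k chains. The depth is constant, so the algorithm is cheap. ∎

We next allow cycles and lengths.

**Lemma 8.** Let J be a digraph with polynomially bounded integer lengths and no negative cycle. Suppose its vertices are partitioned into O(t³) chains of zero-length arcs, one of which is a single vertex s. Then it is cheap to compute g with

dist_J(s, v) ≤ g(v) ≤ w(P) + ‖P‖/t for every s–v walk P.

*Proof.* Call a non-chain arc a *hop*. Let 𝓛 be the set of numbers a·2^i, with integers |a| ≤ 2t³ and i ≥ 0, whose absolute value is at most 2t·max|w|. Then |𝓛| = O(t³ log n). Rounding an integer x up to the form a·2^i adds at most |x|/t³.

Build a layered graph with vertices (x, i, ℓ), for 0 ≤ i ≤ t and ℓ ∈ 𝓛. Its arcs are:

- a copy of every chain for each pair (i, ℓ);
- (x, i, ℓ) → (x, i+1, ℓ);
- (x, i, ℓ) → (y, i+1, ℓ′) for each hop xy, where ℓ′ is ℓ + w(xy) rounded up, provided ℓ′ ∈ 𝓛.

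This graph has at most t⁸ chains, and cross arcs increase i. So Lemma 7 applies.

Form J′ with the same chains as J and the following hops. For each x, chain Q and ℓ, add an arc of length ℓ from x to the first y ∈ Q for which (x, 0, 0) reaches (y, t, ℓ). Its length is at least dist_J(x, y).

Let P be a walk in J with at most t hops. Its rounded partial sums have absolute value at most 2‖P‖, so the total rounding error is at most 2‖P‖/t². Thus J′ has a walk with the same ends and one hop, whose length and mass exceed those of P by at most 2‖P‖/t².

Repeat the construction r = ⌈log_t |V(J)|⌉ = O(1) times. A simple path P becomes a walk with at most one hop. Its length increases by at most

((1 + 2/t²)^r − 1)‖P‖ ≤ ‖P‖/t.

For v ≠ s, let g(v) be the least length of a final arc from s to v or to an earlier vertex of its chain. Put g(s) = 0. The bound extends to all walks, because removing cycles increases neither length nor mass. ∎

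## 5. Exact distances from approximate distances

**Lemma 9.** EXACT on H reduces cheaply to O(1) successive batches of APPROX on subgraphs of H. Each batch has O(|V(H)|) vertices in total.

*Proof.* Infinite offsets can be replaced by a sufficiently large polynomially bounded number.

**Step 1: nonnegative lengths.** This is a constant-depth version of the smoothing technique of Rozhoň, Haeupler, Martinsson, Grunau and Zuzic [RHMGZ].

Shift the offsets into [0, D], and put Δ = ⌊D/λ³⌋. Optimal paths have mass at most D, so APPROX gives g with d ≤ g ≤ d + Δ. If Δ = 0, we are done. Otherwise define

h(v) = min_u [ λ g(u) + (λ+1) dist(u, v) ].

Then λd ≤ h ≤ λg.

To compute h, consider a minimizing u–v path of length L. We have

λ g(u) + (λ+1)L = h(v) ≤ λ g(v) ≤ λ(g(u) + L + Δ).

Hence L ≤ λΔ and g(u) ≤ g(v). Every vertex x on this path satisfies

g(u) − L − Δ ≤ d(v) − L ≤ g(x) ≤ g(u) + L + Δ.

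So g varies by at most ω = 4λΔ on the path. The path therefore lies in one of the sets

V_i = { x : iω ≤ g(x) < (i+2)ω }.

Recursively solve each H[V_i] exactly, with lengths (λ+1)w and offsets λ(g − iω). Adding back λiω and minimizing over i gives h. Each vertex occurs at most twice, and the offsets lie in [0, 8D/λ].

Now set p = ⌊h/(λ+1)⌋ − Δ. Since h(v) ≤ h(u) + (λ+1)w(uv), we have w_p ≥ 0. Also

0 ≤ d − p ≤ d/(λ+1) + 1 + Δ ≤ 2D/λ.

Thus d − p is the solution for lengths w_p and the nonnegative offsets min(b − p, ⌊2D/λ⌋). Solve this instance recursively.

Both recursive batches reduce D by a factor of at least λ/8. The depth is therefore constant.

**Step 2: arbitrary lengths.** We use scaling [Gol]. As in [BNW], a small addition to every length bounds the number of arcs on optimal paths.

Suppose all arcs have length at least −ν, where ν > λ, and all paths have length at least −K. Put w′ = w + ⌈ν/λ⌉, and let h be the solution of (H, w′, 0).

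An optimal path P has w′(P) ≤ 0 and w(P) ≥ −K, so it has at most Kλ/ν arcs. Its negative arcs therefore sum to at least −Kλ, and its w′-mass is at most 2Kλ. APPROX with D = 2Kλ gives g with

h ≤ g ≤ h + ⌊K/λ⌋.

By Step 1, compute the solution π of (H, (w′)⁺, g). Then h ≤ π ≤ g. Since (w′)⁺ reweighted by π is nonnegative, w′_π ≥ min(w′, 0) ≥ −ν. Moreover, every u–v path P satisfies

w′_π(P) ≥ h(v) − h(u) + π(u) − π(v) ≥ −⌊K/λ⌋.

We may therefore repeat with (w′_π, ⌊K/λ⌋) in place of (w, K). Starting from K = nν, we reach K = 0 after r = O(1) repetitions, and then all lengths are nonnegative. The sum p of the potentials satisfies, for the starting lengths,

w_p ≥ −r⌈ν/λ⌉ ≥ −ν/√λ.

Apply this reduction of ν a constant number of times to the lengths nλw. We obtain p with (nλw)_p ≥ −λ. Use Step 1 with lengths (nλw)_p + λ and offsets nλb − p, and add p to the result. This gives the minimum, over paths P to v, of

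nλ·val(P) + λ·(number of arcs of P).

Paths have fewer than n arcs. Dividing by nλ and rounding down gives d(v). ∎

## 6. Approximate distances from smaller exact instances

The next lemma summarizes the routes from a separator path through a piece. It is a many-way, signed version of Thorup's divide-and-conquer construction of connections [Tho].

**Lemma 10.** Let C be a plane digraph without negative cycles. Let (v_j, c_j) be a list of O(n) *entries*, with v_j ∈ C and c_j ∈ ℤ. Put

f_j(v) = min_{i ≥ j} [ c_i + dist_C(v_i, v) ].

Using cheap steps and O(1) batches of EXACT on subgraphs of C, we can compute *records* (j, v, ℓ) with these properties.

1. Every record has ℓ ≥ f_j(v).
2. For every j and every path P from v_j to v, some record (j′, v, ℓ) has j′ ≥ j and ℓ ≤ c_j + w(P) + (|c_j| + ‖P‖)/Λ.
3. Each vertex occurs in at most n^{10τ²} records and EXACT instances.

*Proof.* Run the following procedure for each of the O(log n) relevant powers of two η ≥ 1. Let κ(x) be ⌊x/η⌋ clipped to [−2Λ, 2Λ], with κ(∞) = 2Λ.

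A call receives an interval I of entries and a vertex set A. Initially these are all entries and all vertices. Split I evenly into q = min(β, |I|) intervals I₁, …, I_q. For each a, use EXACT on C[A] to compute

F_a(v) = min { c_j + dist_{C[A]}(v_j, v) : j ∈ I_a ∪ … ∪ I_q, v_j ∈ A }.

Put F_{q+1} = ∞. Output (min I_a, v, F_a(v)) whenever F_a(v) is finite. If |I_a| > 1, recurse on I_a with

A_a = { v ∈ A : κ(F_a(v)) < κ(F_{a+1}(v)) }.

Property 1 is immediate.

Since F_a(v) is nondecreasing in a, each vertex belongs to at most 4Λ of the sets A_a. The depth is at most 2/τ². So each vertex occurs

O(β (4Λ)^{2/τ²} log n) = O(n^{9τ²} log n)

times, which proves property 3.

For property 2, put μ = |c_j| + ‖P‖ and take the least η with μ < 2Λη. Then η − 1 ≤ μ/Λ. Consider the deepest call with j ∈ I and P ⊆ A, and let j ∈ I_a. If I_a = {j}, the record for F_a(v) suffices.

Otherwise some vertex u of P lies outside A_a. Let x be c_j plus the length of P up to u. Then F_a(u) ≤ x and |x| < 2Λη. Hence

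κ(F_{a+1}(u)) = κ(F_a(u)) ≤ ⌊x/η⌋ < 2Λ.

It follows that F_{a+1}(u) ≤ x + η − 1, and in particular a < q. Following the rest of P gives F_{a+1}(v) ≤ c_j + w(P) + η − 1. The corresponding record has index min I_{a+1} > j. ∎

**Lemma 11.** APPROX on N vertices reduces cheaply to O(1) successive batches of EXACT. Each instance has at most N/√t vertices, and each batch has O(n^{10τ²}N) vertices in total.

*Proof.* Throughout, treat connected components separately. Solve any component with at most t³ vertices exactly on one machine.

We maintain a spanning branching F **whose arcs all have nonpositive length**. Initially F has no arcs.

Both phases below use the following operation for a separator Z from Lemma 6. Compute the solution d₀ on H − Z by EXACT, and put d₀ = ∞ on Z. For z ∈ Z, set

b_Z(z) = max{ −2D, min( b(z), min_{u∉Z} [d₀(u) + w(uz)] ) }.

Then b_Z(z) ≥ d(z) and |b_Z(z)| ≤ 2D. A path of mass at most D has value at least −2D. Therefore

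b_Z(z) ≤ val(P) whenever ‖P‖ ≤ D and P meets Z only at its end z. (2)

**Phase 1: reduce the number of trees.** Suppose F has k > t³ trees. Take Z from Lemma 6(a), and compute d₀ and b_Z.

Let π(v) be the distance from Z to v under w⁺. We compute π and a shortest-path branching rooted at Z with one EXACT batch on H − Z. Use lengths nw⁺ + 1, with offsets given by the arcs leaving Z. These lengths are positive, so each reachable vertex outside Z may choose any tight entering arc. Dividing the distances by n and rounding down gives π.

Define a new instance as follows.

- H′ is induced by the vertices with π ≤ D.
- The lengths are w_π.
- The offsets are b_Z on Z and b − π elsewhere.
- The bound is 2D.

Let F′ consist of F[Z] and the chosen shortest-path arcs in H′. It is a spanning branching of H′ with as many trees as F[Z]. Arcs of F[Z] keep their lengths, since π = 0 on Z. Each chosen arc has new length w − w⁺ ≤ 0. The number of trees is O(k/t + t²) ≤ k/√t.

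Let g′ be an E-solution of the new instance, extended by ∞ outside H′. We claim that

g = min(d₀, g′ + π)

is an E-solution of the old instance.

We have g ≥ d because d₀ ≥ d and b_Z ≥ d. Now let ‖P‖ ≤ D. If P avoids Z, then d₀ accounts for it. Otherwise let S be its suffix from its first vertex z in Z to its end v. Every vertex of S has π ≤ D, so S lies in H′. Each arc xy of H′ satisfies

|w_π(xy)| ≤ |w(xy)| + π(x) − π(y),

because w⁺(xy) + π(x) − π(y) ≥ 0. Summing shows that the new mass of S is at most ‖S‖ − π(v) ≤ D. By (2), g′(v) + π(v) ≤ val(P) + E. This proves the claim.

After O(1) repetitions, every remaining component has at most t³ trees. The bound D has grown by only a constant factor.

**Phase 2: solve on a path separator.** Take Z, the paths and the pieces from Lemma 6(b). Compute b_Z.

For each piece C and each designated path Q, list the arcs from Q into C in the order of their tails along Q. Write the j-th arc as z_j v_j, with length c_j. Apply Lemma 10 to this list.

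Build a digraph J on Z and a new vertex s, with four kinds of arcs.

1. An arc s → z of length b_Z(z), for each z ∈ Z.
2. All arcs of H[Z].
3. A *shortcut* z_j → z of length ℓ + w(vz), for each record (j, v, ℓ) and each arc vz with z ∈ Z.
4. Chain arcs. Assign each vertex of Z to one separator path containing it. On each path, join consecutive assigned vertices by arcs of length zero.

Moving forward along a separator path has nonpositive cost. Together with property 1 of Lemma 10, this shows that every arc zz′ of J within Z has length at least dist_H(z, z′). Hence J has no negative cycle, and dist_J(s, z) ≥ d(z).

The graph J has N·t^{O(1)} arcs and O(t³) chains. Apply Lemma 8 to obtain g ≥ d on Z.

To bound g from above, put θ(x) = x + |x|/t, which is increasing. By Lemma 8, g(z) is at most the sum of θ over the arc lengths of any s–z walk in J. Let P be a path in H of mass at most D that ends at z ∈ Z. Translate it into such a walk.

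- Replace its prefix up to the first vertex in Z by an arc from s. By (2), this contributes at most the value of the prefix plus 2D/t.
- Keep each arc e inside Z. It contributes w(e) + |w(e)|/t.
- Consider an excursion X from Z through a piece and back to Z. It begins with entry j of some designated path Q. Lemma 10 supplies j′ ≥ j and a shortcut from z_{j′} to the end of X, of length at most w(X) + ‖X‖/Λ. Follow Q from z_j to z_{j′}, which contributes at most zero, and take the shortcut. The total contribution is at most w(X) + 3‖X‖/Λ.

Therefore g(z) ≤ val(P) + 5D/Λ.

Finally, extend g to H − Z by one EXACT batch with offsets

min( b(v), min_{z∈Z} [g(z) + w(zv)] ).

Cutting a path at its last vertex in Z, if it has one, shows that the result is a (5D/Λ)-solution.

If D₀ is the bound before Phase 1, this error is O(D₀/λ⁴) ≤ D₀/λ³. Every EXACT instance lies in a component or piece from Lemma 6, so it has O(N/t) ≤ N/√t vertices. The total size follows from property 3 of Lemma 10, since each piece has at most four designated paths. ∎

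## 7. Proof of Theorem 1

By Lemmas 9 and 11, a batch of EXACT instances reduces cheaply to O(1) successive batches of EXACT instances. The largest instance shrinks by a factor of √t. The total size grows by a factor of at most n^{11τ²}.

The recursion depth is at most ⌈2/τ⌉. Each level keeps all numbers polynomially bounded. Hence the number of rounds is constant, and every batch has size n^{1+O(τ)}, with an absolute constant in the exponent.

The algorithm thus uses n^{O(τ)} memory per machine and n^{1+O(τ)} memory in total. Choose τ small enough in terms of δ and γ.

To test for a negative cycle, run EXACT with zero offsets. Abort if it exceeds the resource bounds that hold for valid inputs. If it returns p, check whether w_p ≥ 0. Without a negative cycle, the run finishes and the check succeeds. With a negative cycle, no p passes the check.

For distances from a source s, use offset 0 at s and ∞ elsewhere. For a shortest-path tree, use lengths nw + 1. Every cycle then has positive length, so the tight arcs are acyclic. Each reachable vertex other than s chooses one tight entering arc. The resulting paths are also shortest for w. ∎

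## 8. Proofs of the corollaries

**Corollary 2.** We use the duality of Miller and Naor [MN], treating each component separately.

Represent a flow by an antisymmetric function f with f(uv) ≤ c(uv). Missing arcs have capacity zero. If supplies and demands do not balance, there is no feasible flow. Otherwise route them along a spanning tree, ignoring capacities. Subtree sums give this routing f₀.

Circulations in a connected plane graph are exactly the differences of face potentials. So every routing has the form

f(uv) = f₀(uv) + p(right(uv)) − p(left(uv)).

Give the dual arc from left(uv) to right(uv) the length c(uv) − f₀(uv). A feasible flow exists exactly when the dual has no negative cycle. In that case the solution with zero offsets supplies an integral p.

It remains to draw an equivalent of the dual with straight segments, as is also done in [CZ].

- For each edge e, place two *side points* at its midpoint ± εe^⊥.
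- For each corner at a vertex v, place a point v + εa. Here a is an integer vector splitting the corner into two positive angles of at most 180°. One can use plus or minus the sum of the two edge vectors, or a perpendicular vector for a straight corner.
- Join each corner point to its two adjacent side points by zero-length arcs in both directions.
- Join the two side points of each edge by its two dual arcs.

For ε = n^{−c} with c a sufficiently large constant, each corner segment stays in its own half-corner and close to its own half-edge. So there are no crossings. Scaling makes the coordinates integral. Each face has become a zero-length bidirected cycle, and Theorem 1 applies.

For maximum flow, test t candidate values in parallel and repeat on the remaining interval. This takes O(1) stages and costs a factor t in memory. Reachability in the residual graph gives a minimum cut.

For perfect matching, obtain the bipartition from depth parity in a spanning forest. Direct all edges from one side to the other with unit capacity, and impose unit supplies and demands. An integral feasible flow is a perfect matching. ∎

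**Corollary 3.** Each sequence problem is a shortest-path problem in its usual dynamic-programming grid. The grid has O(n²) vertices, horizontal and vertical arcs, and at most one diagonal per cell. It is an acyclic plane digraph. For LCS, give matching diagonals length −1 and all other arcs length 0. Apply Theorem 1 with δ/2 and γ/2.

For all-pairs distances, run Theorem 1 from all n sources in parallel. ∎
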